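\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\no}{\mathrm{no}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Fitt}{Fitt}
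\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Kida's formula for $p$-adic $L$-functions]{Kida's formula for modular $p$-adic $L$-functions in non-abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a $p$-ordinary newform of weight two and trivial character whose residual representation has non-solvable image.
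We prove Kida's formula for the $p$-adic $L$-function of $f$ in every finite $p$-extension of $\Q$, abelian or not.
We also show, without assuming $\mu=0$, that the twists of this function by Artin representations of $p$-groups are integral with respect to the periods of $f$ and satisfy the congruence predicted by non-commutative Iwasawa theory.
Both results come from an integral period relation for base change, which we prove by combining Smith theory with equivariant presentations of Galois deformation rings.
As an application, Rohrlich's non-vanishing theorem for a non-CM elliptic curve extends to all finite $p$-extensions of $\Q$, for almost all ordinary primes $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $p$ be an odd prime.
Kida's formula \cite{Kid80} computes how a $\lambda$-invariant changes in a $p$-extension of number fields, provided that the $\mu$-invariant vanishes.
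On the algebraic side of Iwasawa theory it is well understood.
Hachimori--Matsuno \cite{HM99} proved it for Selmer groups of elliptic curves, and Kataoka \cite{Kat24} showed that such formulas follow from the perfectness of Selmer complexes.
The $p$-extension is arbitrary in these results.

The main conjecture predicts the same formula for $p$-adic $L$-functions.
For a modular form $f$ and an abelian $p$-extension of $\Q$, this is a theorem of Matsuno \cite{Mat00} and Pollack--Weston \cite{PW06}.
There the $L$-function factors into Dirichlet twists, and these are congruent because they are periods of a single integral cohomology class.

A $p$-extension is a tower of abelian extensions, but the argument cannot simply be repeated.
Over an intermediate field $F$, congruences between twists are available when $L$-values are divided by the period of an integral class on the Hilbert modular variety.
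The factorization over the previous field, on the other hand, involves a power of the period of $f$.
One needs these two periods to agree up to a $p$-adic unit.
We prove that they do.

\subsection{Main results}\label{ss:main}

Fix an isomorphism $\C\simeq\ol{\Q}_p$.
Let $\cO$ be the integer ring of a finite extension of $\Q_p$, enlarged whenever necessary, with uniformizer $\varpi$ and residue field $k$.
Throughout the paper, $f$ is a newform of weight two on $\Gamma_0(N)$, and $\rho_f$ is its Galois representation over $\cO$, with determinant the cyclotomic character $\chi_{\cyc}$.
We always impose the following.

\begin{ass}\label{ass:f}
We have $p\nmid 2N$, the form $f$ is ordinary at $p$, and the reduction $\ol{\rho}$ of $\rho_f$ has non-solvable image.
\end{ass}

\subsubsection{The algebraic theorem}

Let $\Delta=\langle\sigma\rangle$ be a group of order $p$.
We consider augmented $\cO$-algebras presented by $n$ free $\Delta$-orbits of variables and $n$ orbits of relations, and call them $\Delta$-balanced.
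This is a non-linear counterpart of a perfect complex over $\cO[\Delta]$ of Euler characteristic zero.
In \S\ref{sec:alg} we show that certain Galois deformation rings are $\Delta$-balanced, and we prove the following.

\begin{thm}[Theorem \ref{thm:alg}]\label{thm:A}
Let $R'$ be $\Delta$-balanced, let $R$ be its ring of coinvariants, and let $I'$ and $I$ be the augmentation ideals.
Then $\Fitt_{R'}(I')$ and $\Fitt_R(I)$ have generators $t'$ and $t$ such that $t'$ is congruent, modulo $\varpi$ and traces, to the norm of any lift of $t$.
\end{thm}

\subsubsection{The period relation}

Let $\alpha$ be the unit root of $X^2-a_p(f)X+p$, and let $f_\alpha$ be the corresponding $p$-stabilization.
For a sign $\varepsilon$, choose $\Omega^\varepsilon\in\C^\times$ so that the $\varepsilon$-part of the modular symbol of $2\pi i f_\alpha(z)dz/\Omega^\varepsilon$ is $\cO$-valued and nonzero modulo $\varpi$.

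\begin{thm}[Theorem \ref{thm:period}]\label{thm:B}
Let $F$ be a subfield of a finite Galois $p$-extension of $\Q$.
The cohomological period of parallel sign $\varepsilon$ of the base change of $f$ to $F$ equals $(\Omega^\varepsilon)^{[F:\Q]}$ up to a $p$-adic unit.
\end{thm}

The precise meaning is given in \S\ref{ss:statement}.
No condition is placed on the ramification of $F$, even at $p$.

Here is the idea of the proof.
For a cyclic extension $F'/F$ of degree $p$, Smith theory turns a mod $p$ cohomology class over $F$ into one over $F'$ whose periods are the $p$-th powers of the original ones.
There is no reason for this class to come from the base change of $f$.
Multiplication by $t'$ forces it to do so, and Theorem \ref{thm:A} tells us what this multiplication does to the periods.

\subsubsection{Arithmetic applications}

Let $\Q_\infty/\Q$ be the cyclotomic $\Z_p$-extension, and put $\Gamma=\Gal(\Q_\infty/\Q)$ and $\Lambda=\cO[[\Gamma]]$.
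Let $\be$ be the standard additive character of $\A_\Q/\Q$, and let $\nu$ be the unramified character of $\Q_p^\times$ with $\nu(p)=\alpha p^{-1/2}$.
For a finite set of primes $S\ni p$ and an Artin representation $\tau$ of $\Q$ on which complex conjugation acts as a scalar $\varepsilon$, we put
\begin{equation}\label{eq:defL}
\cL_S(\tau)=\frac{L_S(f,\tau,1)}{\gamma(1/2,\tau|_{\Q_p}\otimes\nu,\be_p)\,(\Omega^\varepsilon)^{\dim\tau}}.
\end{equation}
Here $L_S$ omits the Euler factors in $S$, and $\gamma$ is the local gamma factor.
For Dirichlet characters this is the interpolation formula of \cite{MTT86}, up to Euler factors and Gauss sums away from $p$.

\begin{thm}[Theorem \ref{thm:cong}]\label{thm:C}
Let $\tau$ be an Artin representation of $\Q$ whose image is a $p$-group, and let $\eta$ be a Dirichlet character.
Suppose that $S$ contains the primes dividing $Np$ and those at which $\tau$ or $\eta$ ramifies.
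Then there is $\bL_S(\tau\otimes\eta)\in\Lambda$ whose value at each finite order character $\kappa$ of $\Gamma$ is $\cL_S(\tau\otimes\eta\kappa)$, and
\[
\bL_S(\tau\otimes\eta)\equiv\bL_S(\eta)^{\dim\tau}\pmod{\varpi}.
\]
\end{thm}

In \S\ref{sec:arith} we deduce the following, for every finite Galois $p$-extension $F/\Q$.
\begin{itemize}
\item[\S\ref{ss:kida}:]
The $p$-adic $L$-function of $f$ over $F$ has $\mu=0$ if and only if the one over $\Q$ does.
In that case their $\lambda$-invariants satisfy Kida's formula.
\item[\S\ref{ss:nonvan}:]
If $\mu=0$ over $\Q$, then $L(f/F,\kappa,1)\neq0$ for all but finitely many $\kappa$.
\item[\S\ref{ss:ell}:]
For a non-CM elliptic curve over $\Q$ and all but finitely many ordinary $p$, the algebraic and analytic $\mu$-invariants over $F$ vanish and the two $\lambda$-invariants agree.
\end{itemize}
We prove no new case of $\mu=0$ over $\Q$.
As for the main conjecture over $F$, we obtain the equality of the invariants but not the equality of the ideals.

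\subsection{Review of previous work}\label{ss:review}

Sinnott \cite{Sin84} proved the analytic Kida formula for the $p$-adic $L$-functions of totally real fields, where no transcendental period intervenes.
Integrality and congruences as in Theorem \ref{thm:C} are predicted by the conjectures of Coates--Fukaya--Kato--Sujatha--Venjakob \cite{CFKSV05}.
For Kummer extensions they were tested numerically in \cite{DD07} and studied with automorphic periods in \cite{BD07,DW08}.
The comparison of automorphic and motivic periods is the main obstacle in that approach.
Those extensions are not totally real, and we do not treat them.

Integral period relations for base change go back to conjectures of Doi--Hida--Ishii \cite{DHI98}; see Tilouine--Urban \cite{TU22} for quadratic extensions.
Rohrlich \cite{Roh84} proved the non-vanishing of almost all cyclotomic twists over abelian fields by analytic means.
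For $\mu=0$ over $\Q$, there are recent results at $p=3$ \cite{HY26} and at all large $p$ \cite{Gre26}.
They make some of our applications unconditional.

Several ideas are borrowed.
The use of Smith theory for cyclic base change, including its compatibility with Hecke operators, is due to Treumann--Venkatesh \cite{TV16}.
The norm map into Tate cohomology appears in a similar role in Feng \cite{Fen24}.
The determinant $t$ is familiar from the criteria for complete intersections \cite{dSRS97}.
The description of coinvariants of deformation rings is in the style of Hida's control theorems \cite{Hid00}, and our count of relations is an equivariant form of Mazur's \cite{Maz89}.
The new point is that the determinant is compatible with the norm, so that Smith theory controls an individual eigenform in characteristic zero.
We use an $R=T$ theorem only over $\Q$.

\section{The key algebraic theorem}\label{sec:alg}

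\subsection{Balanced rings}\label{ss:balanced}

An \emph{augmented algebra} is a complete noetherian local $\cO$-algebra $R$ together with a homomorphism of $\cO$-algebras $R\to\cO$.
We write $I$ for the kernel.
The initial Fitting ideal $\Fitt_R(I)$ annihilates $I$.

\begin{lem}\label{lem:fitt}
Suppose that $R=\cO[[x_1,\dots,x_n]]/(g_1,\dots,g_n)$, with $I=(x_1,\dots,x_n)$ and $g_i=\sum_l a_{il}x_l$.
Then $\Fitt_R(I)$ is generated by $\det(a_{il})$.
\end{lem}

\begin{proof}
The relations among the generators $x_l$ of $I$ are the $1$-cycles of the Koszul complex $(\bigwedge^\bullet R^n,\partial)$.
They are generated by the rows of $(a_{il})$ and the boundaries.
If $v_1=\partial w$ and $v_2,\dots,v_n$ are cycles, then
$v_1\wedge\dots\wedge v_n=\partial(w\wedge v_2\wedge\dots\wedge v_n)=0$.
So only the minor $\det(a_{il})$ can be nonzero.
\end{proof}

For a commutative ring with an action of $\Delta$, put $\Tr x=\sum_j\sigma^jx$ and $\Nm x=\prod_j\sigma^jx$.
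The traces form an ideal in the ring of invariants, and $\Nm$ is a ring homomorphism modulo this ideal.
The ring of coinvariants, written with a subscript $\Delta$, is the quotient by the ideal generated by all $\sigma x-x$.

\begin{defn}
Let $P=\cO[[x_{ij}\mid 1\le i\le n,\ j\in\Z/p]]$, with $\sigma x_{ij}=x_{i,j+1}$ and augmentation $x_{ij}\mapsto0$.
An augmented algebra with an action of $\Delta$ is \emph{$\Delta$-balanced} if, for some $n$, it has the form
\[
P/(\sigma^jg_i\mid 1\le i\le n,\ j\in\Z/p)
\]
with $g_1,\dots,g_n$ in the augmentation ideal of $P$.
\end{defn}

\begin{thm}\label{thm:alg}
Let $R'$ be $\Delta$-balanced and put $R=R'_\Delta$.
There are a $\Delta$-invariant generator $t'$ of $\Fitt_{R'}(I')$ and a generator $t$ of $\Fitt_R(I)$ such that
\[
t'-\Nm\wt{t}\in\varpi R'+\Tr R'
\]
for every lift $\wt{t}\in R'$ of $t$.
\end{thm}

\begin{proof}
Write $g_i=\sum_{l,m}a_{ilm}x_{lm}$.
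Let $t'\in P$ be the determinant of the matrix with entry $\sigma^j(a_{i,l,m-j})$ in row $(i,j)$ and column $(l,m)$.
By Lemma \ref{lem:fitt}, it generates $\Fitt_{R'}(I')$.
Applying $\sigma$ permutes the rows and the columns in the same way, so $t'$ is invariant.

Let a bar denote the map $P\to P_\Delta=\cO[[x_1,\dots,x_n]]$ with $x_{ij}\mapsto x_i$, and put $A_m=(\ol{a}_{ilm})_{i,l}$.
We have $R=P_\Delta/(\ol{g}_1,\dots,\ol{g}_n)$, so $t=\det(\sum_mA_m)$ generates $\Fitt_R(I)$.
If $C$ is the cyclic permutation matrix of size $p$, then $\ol{t'}=\det(\sum_mA_m\otimes C^m)$.
Over $k$, the matrix $C$ is conjugate to a unipotent triangular matrix.
Hence $\ol{t'}\equiv t^p\pmod\varpi$.

Lift $t$ to $\wt{t}\in P$.
Then $t'-\Nm\wt{t}$ is an invariant element of $P/\varpi$ with trivial image in $P_\Delta/\varpi$.
Since $\Delta$ permutes the monomials, each invariant element of $P/\varpi$ is the sum of a trace and a power series in the elements $\Nm x_{i0}$.
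The bar map kills traces and sends $\Nm x_{i0}$ to $x_i^p$.
Therefore $t'-\Nm\wt{t}$ is a trace in $P/\varpi$.
Finally, the ring homomorphism $\Nm$ kills every $\sigma x-x$ modulo traces, so the choice of the lift is immaterial.
\end{proof}

\subsection{Deformation rings}\label{ss:def}

Until the end of \S\ref{sec:hilbert}, we fix a finite Galois $p$-extension $\wt{F}/\Q$.
It is totally real, since its degree is odd.
We also fix a finite set $S$ containing the primes that divide $Np$ or ramify in $\wt{F}$.
The letter $F$ denotes a subfield of $\wt{F}$, of degree $d$.
A \emph{cyclic step} is a Galois extension $F'/F$ of degree $p$ inside $\wt{F}$, and then $\Delta=\Gal(F'/F)$.
Every $F$ is reached from $\Q$ by cyclic steps, because subgroups of $p$-groups are subnormal.

Put $\cO_{F,p}=\cO_F\otimes\Z_p$.
Using a normal basis and the exponential map, we choose an open subgroup $\wt{U}\subset1+p\cO_{\wt{F},p}$ that is free of rank one over $\Z_p[\Gal(\wt{F}/\Q)]$.
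Let $U_F$ be its subgroup of $\Gal(\wt{F}/F)$-invariants.
In a cyclic step, $U_{F'}$ is free of rank $d$ over $\Z_p[\Delta]$, and
\begin{equation}\label{eq:U}
N_{F'/F}(U_{F'})=U_{F'}^\Delta=U_F.
\end{equation}
These subgroups will take care of wild ramification at $p$.

Let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified outside $S$ and $\infty$.
The image of $G_{F,S}$ under $\ol{\rho}$ is non-solvable.
In particular $\ol\rho|_{G_{F,S}}$ is absolutely irreducible and not induced from a character.
For $v\mid p$, the decomposition group $G_v$ stabilizes a line in $\ol{\rho}$ with unramified quotient.
Inertia acts on this line through a character of order $p-1$.

A deformation of $\ol{\rho}|_{G_{F,S}}$ is \emph{nearly ordinary} if, for each $v\mid p$, this line lifts to a $G_v$-stable direct summand.
Such a lift is unique.
Let $R_F^{\no}$ be the universal ring of nearly ordinary deformations with determinant $\chi_{\cyc}$.
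We impose no condition at the other primes in $S$.
This ring is topologically generated by traces \cite{Car94}.
By local class field theory, the quotient characters at $p$ give a homomorphism $\beta\colon(F\otimes\Q_p)^\times\to(R_F^{\no})^\times$.
We put
\[
R_F=R_F^{\no}/(\beta(u)-1\mid u\in U_F).
\]
Both rings are augmented by $\rho_f$.
Let $I_F\subset R_F$ be the augmentation ideal.

\begin{prop}\label{prop:def}
\begin{itemize}
\item[(1)] In a cyclic step, $\Delta$ acts on $R_{F'}$, and restriction of deformations induces $(R_{F'})_\Delta\simeq R_F$.
\item[(2)] The ring $R_{F'}$ is $\Delta$-balanced.
\item[(3)] For some $n$, the augmented algebra $R_\Q^{\no}$ has a presentation with $n$ variables and $n-1$ relations.
\end{itemize}
\end{prop}

\begin{proof}
Write $G=G_{F,S}$, $G'=G_{F',S}$ and $A=R_{F'}^{\no}$.
Let $\rho$ be a universal lift over $A$.

(1) Let $g\in G$.
By universality, there are a unique endomorphism $g$ of $A$ and a matrix $\wt\rho(g)$ lifting $\ol\rho(g)$ such that
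\[
\rho(ghg^{-1})=\wt\rho(g)\cdot g(\rho(h))\cdot\wt\rho(g)^{-1}\qquad(h\in G').
\]
By Schur's lemma, the matrix is unique up to a scalar congruent to $1$.
As $p$ is odd, the condition $\det\wt\rho(g)=\chi_{\cyc}(g)$ determines it.
Uniqueness shows that we obtain an action of $\Delta$ on $A$ and a continuous cocycle
\[
\wt\rho\colon G\to\GL_2(A),\qquad\wt\rho(g_1g_2)=\wt\rho(g_1)\cdot g_1(\wt\rho(g_2)),
\]
which extends $\rho$.
The resulting semilinear action of $G_v$ preserves the ordinary line, again by uniqueness.

Over $A_\Delta$, the cocycle becomes a nearly ordinary representation of $G$.
The same use of Schur's lemma shows that a deformation of $\ol\rho|_G$ with determinant $\chi_{\cyc}$ is determined by its restriction to $G'$.
Thus $A_\Delta\simeq R_F^{\no}$.
The character $\beta$ for $F'$ is $\Delta$-equivariant, and it maps to $\beta\circ N_{F'/F}$.
So (1) follows from \eqref{eq:U}.

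(2) Let $\fg=\ad^0\ol\rho$, and let $\fb_v\subset\fg$ be the stabilizer of the ordinary line.
Write $H^i_f$ for the cohomology of the Selmer complex
\[
\Cone\Big(C^\bullet(G,\fg)\oplus\bigoplus_{v\mid p}C^\bullet(G_v,\fb_v)\to\bigoplus_{v\mid p}C^\bullet(G_v,\fg)\Big)[-1].
\]
We have $H^0(G,\fg)=H^0(G,\fg(1))=0$.
This gives $H^0_f=0$ and, by Poitou--Tate duality, $H^3_f=0$.
Since $H^0(G_v,\fg/\fb_v)=0$, the tangent space of $R_F^{\no}$ is $H^1_f$.
As $\ol\rho$ is odd, the global and local Euler characteristic formulas give
\begin{equation}\label{eq:euler}
\dim H^1_f-\dim H^2_f=2d-d=d.
\end{equation}

Choose generators $y_1,\dots,y_n$ of the augmentation ideal of $A$.
Let $J$ be the kernel of the surjection $P\to A$ with $x_{ij}\mapsto\sigma^jy_i$.
Put
\[
J_0=\fm_PJ+(\sigma-1)J,\qquad D=J/J_0,\qquad B=P/J_0.
\]
Then $B\to A$ is an equivariant surjection whose kernel $D$ is killed by the maximal ideal and fixed by $\Delta$.

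Choose a continuous set-theoretic lift of $\wt\rho$ to $\GL_2(B)$ with determinant $\chi_{\cyc}$.
For each $v\mid p$, choose also such a lift of $\wt\rho|_{G_v}$ that semilinearly preserves a lift of the ordinary line.
The coboundaries of these lifts, together with their differences on the groups $G_v$, form a $2$-cocycle of the Selmer complex tensored with $D$.
Its class defines a linear map $o\colon D^\vee\to H^2_f$.

Suppose that $u\neq0$ and $o(u)=0$, and put $B_u=B/\ker u$.
We can then correct the lifts and the lines so as to get a nearly ordinary cocycle $G\to\GL_2(B_u)$ lifting $\wt\rho$.
Its restriction to $G'$ defines a section $A\to B_u$.
The cocycle relation shows that this section is $\Delta$-equivariant.
Subtracting $P\to A\to B_u$ from the projection $P\to B_u$, we obtain an invariant derivation $P\to k$ whose restriction to $J$ is $u$.

Thus $\ker o$ lies in the image of $\Der_\cO(P,k)^\Delta\to D^\vee$.
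The source of this map has dimension $n$.
Its kernel is $\Der_\cO(A_\Delta,k)=H^1_f$.
By \eqref{eq:euler},
\[
\dim D\le\dim H^2_f+n-\dim H^1_f=n-d.
\]
The ring $k[\Delta]$ is local, so Nakayama's lemma shows that $J$ is generated by the orbits of $n-d$ elements.
Passing from $A$ to $R_{F'}$ adds the orbits of the $d$ elements $\beta(u_i)-1$, where $u_1,\dots,u_d$ is a $\Z_p[\Delta]$-basis of $U_{F'}$.
This proves (2).

(3) Repeat the count in (2) for $F=\Q$ with the trivial group in place of $\Delta$.
\end{proof}

\section{Application to Hilbert modular forms}\label{sec:hilbert}

\subsection{Statement of the theorem}\label{ss:statement}

Fix a sign $\varepsilon$.
We first choose an auxiliary twist for which $\mu=0$ is known.
The following lemma is standard.

\begin{lem}\label{lem:xi}
There are an odd prime $r\nmid Np$ and a Dirichlet character $\xi$ modulo $pr$ of sign $\varepsilon$ such that the $p$-adic $L$-function of $f$ twisted by $\xi$ is nonzero modulo $\varpi$.
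\end{lem}

\begin{proof}
Let $[x]\in k$ be the reduction of the normalized symbol of $f_\alpha$ on the path from $x$ to $\infty$.
Since $\ol\rho$ is irreducible, the homomorphism $g\mapsto[gx]-[x]$ on $\Gamma_0(Np)$ is nonzero.
So some cusp $a/pb$ in the orbit of $1/p$ has $[a/pb]\neq0$, where $(a,pb)=(b,N)=1$.
Lower triangular unipotent matrices do not change the symbol, so we may replace $b$ by any element of $b+Na\Z$.
By Dirichlet's theorem we may take $b=r$ to be a large prime with $r\equiv-1\pmod p$.
The group $(\Z/pr)^\times$ then has order prime to $p$.
Hence some Fourier coefficient of $a\mapsto[a/pr]$ is nonzero.
By \cite{MTT86}, this coefficient is the constant term of a $\Lambda$-multiple of the $p$-adic $L$-function of the corresponding twist.
\end{proof}

We enlarge $S$ so that $r\in S$.
Let $\Sigma$ be the set of places of $F$ above $S\setminus\{p\}$, and put $F_\Sigma=\prod_{v\in\Sigma}F_v$.
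Let $\bG=\PGL_2$ and $a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$.
Fix $s\geq1$ with $1+p^s\cO_{\wt{F},p}\subset\wt{U}$.
Let $\mu_F$ be the prime-to-$p$ torsion subgroup of $\cO_{F,p}^\times$, and put
\[
K_p=\left\{\begin{pmatrix}a_1&b\\c&a_2\end{pmatrix}\in\bG(\cO_{F,p})\ \middle|\ c\equiv0\bmod p^s,\ a_1/a_2\in\mu_FU_F\right\}.
\]
A \emph{level} is an open subgroup $K=K_\Sigma K_pK^S$ of $\bG(\widehat{\cO}_F)$ that is maximal outside $S$ and congruent to $1$ modulo $r$.
It defines a manifold
\[
X_K=\bG(F)\backslash\big(\bG(\A_{F,f})\times(\C\setminus\R)^d\big)/K.
\]
A class in $\varinjlim_KH^d_c(X_K,\C)$ is \emph{integral} if it comes from $H^d_c(X_K,\ol{\Z}_p)$ for some level $K$.
Integral classes are stable under $\bG(F_\Sigma)$.

Let $\pi_F$ be the base change of $f$ to $F$.
It exists by Langlands' cyclic base change, and it is cuspidal because $\rho_f|_{G_{F,S}}$ is irreducible.
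We use the Whittaker model of its finite part with respect to $\be^{-1}\circ\Tr_{F/\Q}$, and identify a local vector with its Kirillov function.
A vector is \emph{admissible} if it has the form $W=W_\Sigma\otimes W_p\otimes W^S$, where $W^S$ is the normalized spherical vector and $W_p$ is the ordinary vector
\[
W_p(y)=\nu(N_{F/\Q}\,y)\,|y|^{1/2}\,1_{\fd^{-1}}(y).
\]
Here $\fd$ is the different.
The operator $U_p$ of the double coset of $a(p)$ acts on $W_p$ as $\alpha^d$.
For an open subgroup $V$ of $\prod_{v\in\Sigma}\cO_{F_v}^\times$, let $W_V$ be the admissible vector whose $\Sigma$-component is the indicator function of $V$.
When $V$ is the full unit group, this is the $p$-stabilized newform with its Euler factors in $\Sigma$ removed.

Let
\[
\delta(W)\in\varinjlim_KH^d_c(X_K,\C)
\]
be the Eichler--Shimura class of $W$ on which complex conjugation in each factor $\C\setminus\R$ acts as $\varepsilon$.
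The equivariant map $\delta$ is canonical up to a scalar, which we now fix by means of $L$-values.

Suppose that $a(V)\subset K_\Sigma$.
For $n\ge s$, put
\[
V_n=V\times(1+p^n\cO_{F,p})\times\prod_{v\nmid S}\cO_{F_v}^\times,\qquad Y_n=F^\times\backslash\A_F^\times/V_n.
\]
This is a Lie group of dimension $d$, and we give it an invariant orientation.
With $g_n=\left(\begin{smallmatrix}p^n&1\\0&1\end{smallmatrix}\right)$ placed at $p$, there is a proper map
\[
j_n\colon Y_n\to X_K,\qquad y\mapsto[a(y_f)g_n,\ y_\infty\sqrt{-1}].
\]
We have $g_n\left(\begin{smallmatrix}p&b\\0&1\end{smallmatrix}\right)\in a(1+p^nb)g_{n+1}K_p$.
So, for a locally constant function $\phi$ on $Y_n$ and a class $z\in H^d_c(X_K,-)$,
\begin{equation}\label{eq:dist}
\int_{Y_{n+1}}\phi\cdot j_{n+1}^*z=\int_{Y_n}\phi\cdot j_n^*(U_pz).
\end{equation}

By a \emph{character} $\psi$ of $F$ we mean a finite order Hecke character that is unramified outside $S$ and has sign $\varepsilon$ at all real places.
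We identify it with a Galois character and write $\Ind\psi$ for its induction to $\Q$.
The next statement is the usual formula for modular symbols (cf.\ \cite{Man76,Dim13}).

\begin{prop}\label{prop:birch}
We can scale $\delta$ so that the following holds.
If $W$ is admissible and fixed by $a(V)$, and $\psi$ is trivial on $V$, then for large $n$
\[
\alpha^{-dn}\int_{Y_n}\psi\cdot j_n^*\delta(W)=Z(W,\psi)\,\cL_S(\Ind\psi),
\qquad Z(W,\psi)=\sum_{y\in F_\Sigma^\times/V}W_\Sigma(y)\psi(y).
\]
\end{prop}

\begin{proof}
The integral is the Hecke integral of the $g_n$-translate of the cusp form, for the measure that gives $V_n$ volume one.
It factors into local integrals.
The infinite places give a nonzero constant, the places outside $S$ give $L_S(f,\Ind\psi,1)$, and those in $\Sigma$ give $Z(W,\psi)$.
Up to a constant, the factor at $p$ is
\[
\alpha^{dn}\int_{p^{-n}\fd^{-1}}\be^{-1}(\Tr_{F/\Q}y)\,\psi(y)\,\nu(N_{F/\Q}\,y)\,|y|^{1/2}\frac{dy}{|y|}.
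\]
By Tate's local functional equation, this equals $\alpha^{dn}$ divided by the product of the gamma factors of $\psi_v\cdot(\nu\circ N_{F_v/\Q_p})$ at $1/2$.
By inductivity, that product differs from the gamma factor in \eqref{eq:defL} by a constant.
None of these constants depends on $W$, $V$, $\psi$ or $n$.
\end{proof}

With this normalization, the periods of $\delta(W_V)$ are exactly the numbers $\cL_S(\Ind\psi)$, in which $L$-values are divided by $(\Omega^\varepsilon)^d$.
The period relation takes the following form.

\begin{thm}\label{thm:period}
For every $F\subset\wt{F}$ and every $V$, the class $\delta(W_V)$ is integral and primitive.
That is, $c\,\delta(W_V)$ is integral if and only if $c\in\ol\Z_p$.
\end{thm}

\subsection{$p$-adic $L$-functions and Hecke modules}\label{ss:prelim}

By \eqref{eq:dist}, the integrals in Proposition \ref{prop:birch} define a bounded measure on $\varprojlim_n\pi_0(Y_n)$.
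Twisting by $\psi$ and pushing forward to $\Gamma$, we obtain $\bL(W,\psi)\in\Lambda[1/p]$.
Its value at $\kappa$ is $Z(W,\psi\kappa)\cL_S(\Ind\psi\otimes\kappa)$.

Let $V$ be small, so that it is killed by $\psi$ and its pro-order is prime to $p$.
We put
\[
\bL_S(\Ind\psi)=\bL(W_V,\psi)\in\Lambda[1/p].
\]
Shrinking $V$ in the definition of $Y_n$ multiplies the integrals of a fixed class by an integer prime to $p$.
Consequently:
\begin{equation}\label{eq:int}
\begin{gathered}
\text{if the classes $\delta(W_V)$ are integral, then $\bL_S(\Ind\psi)\in\Lambda$,}\\
\text{and its reduction modulo $\varpi$ depends only on $\psi\bmod\varpi$.}
\end{gathered}
\end{equation}

The inverse Euler factor of $\pi_F\otimes\psi\kappa$ at $v\nmid p$, evaluated at the central point, is interpolated by an element $E_v(\psi)\in\Lambda$.
This is a polynomial in the Frobenius element with constant term $1$.
Since Frobenius has infinite order in $\Gamma$, we have $E_v(\psi)\not\equiv0\pmod\varpi$.

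\begin{lem}\label{lem:kir}
Let $W$ be admissible.
\begin{itemize}
\item[(1)] If $\delta(W)$ is integral, then so is $W_\Sigma(y)\delta(W_V)$, for all $y\in F_\Sigma^\times$ and all $V$.
\item[(2)] We have $\prod_{v\in\Sigma}E_v(\psi)\cdot\bL(W,\psi)=B\cdot\bL_S(\Ind\psi)$, where $B$ is a finite linear combination of elements of $\Gamma$ whose coefficients lie in the $\ol\Z_p$-span of the values of $W_\Sigma$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Upper triangular unipotent matrices multiply $W_\Sigma$ by additive characters.
The support of $W_\Sigma$ is bounded, and compact subgroups of $F_\Sigma$ have pro-order prime to $p$.
Let $V'\subset V$ be an open subgroup such that $W_\Sigma$ is constant on $yV'$.
By Fourier inversion, $W_\Sigma(y)1_{yV'}$ is a finite $\ol\Z_p$-linear combination of unipotent translates of $W_\Sigma$.
Summing diagonal translates of it, we obtain $W_\Sigma(y)1_V$.

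(2) Regard $Z(W,\psi\kappa)$ as a formal series in variables $\kappa(v)$, for $v\in\Sigma$.
Its product with the inverse local $L$-factors is a Laurent polynomial, by the definition of these factors.
The inverse factors have coefficients in $\ol\Z_p$, which gives the claim.
\end{proof}

Let $\fm$ be the maximal ideal attached to $\ol\rho|_{G_{F,S}}$ in the algebra of Hecke operators $T_v$, $v\nmid S$.
Let $e=\lim U_p^{m!}$ be the ordinary projector.
We use the following facts.

\begin{itemize}
\item[(i)]
Every system of Hecke eigenvalues in $H^*_c(X_K,\ol{k})$ has an associated Galois representation.
Moreover, $H^i_c(X_K,k)_\fm=0$ for $i\neq d$.

For the Shimura variety of $\GL_2$ at neat level, these are theorems of Scholze \cite{Sch15} and Caraiani--Tamiozzo \cite{CT23}; the latter requires only that $p$ be odd and the residual image be non-solvable.
To pass to $X_K$, take the elements of $\GL_2(\widehat\cO_F)$ that are congruent to $1$ modulo $r$ and map to $K$.
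Then $X_K$ is the quotient of the corresponding Shimura variety by the ray class group modulo $r$, acting through the center.
Taking determinants shows that the stabilizer of a connected component is killed by $2$.
So pullback is injective on cohomology with coefficients in $k$.

It follows that $H^d_c(X_K,\cO)_\fm$ is free over $\cO$, with reduction $H^d_c(X_K,k)_\fm$.

\item[(ii)]
The ring $R_F$ acts on $eH^d_c(X_K,\cO)_\fm$, with the trace of Frobenius at $v\nmid S$ acting as $T_v$.
For $u\in\cO_{F,p}^\times$, the element $\beta(u)$ acts as $a(u)$.

Indeed, this module is torsion-free by (i), and only cusp forms contribute to it.
So the algebra generated by the $T_v$ is reduced and carries a deformation of $\ol\rho$ \cite{Car94}.
At each of its points the representation is nearly ordinary, and the quotient character gives the action of $a(u)$ on the ordinary vector \cite{Hid89}.
As $a(\mu_F)\subset K_p$, this character is residually unramified.
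The ordinary line at $v$ is an eigenline of an inertia element with distinct residual eigenvalues, so it is defined over the Hecke algebra.

\item[(iii)]
Let $F=\Q$ and $R_0=R_\Q^{\no}/(\beta(1+p)-1)$.
Let $f_S$ be the form obtained from $f_\alpha$ by removing the Euler factors in $\Sigma$, and let $N_Sp$ be its level.
Then $R_0$ is a finite flat complete intersection over $\cO$.
The localization $M_0$ of $H^1(X_0(N_Sp),\cO)$ at the maximal ideal of $f_S$ in the full Hecke algebra is free over $R_0$.

This is the theorem of Wiles, Taylor--Wiles and Diamond \cite{Wil95,TW95,Dia96}, together with the multiplicity one theorem \cite[Theorem 2.1]{Wil95}.
Their hypotheses hold because $\ol\rho$ is ordinary, $p$-distinguished, and absolutely irreducible over $\Q(\mu_p)$.
Since $p$ is odd, twisting allows one to fix the determinant.
\end{itemize}

We now single out one level for each $F$.
Let $h\geq1$, and let $N_1$ be an integer whose prime divisors are exactly the elements of $S\setminus\{p,r\}$.
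They will be chosen in Proposition \ref{prop:base}, independently of $F$.
Let $K_F$ be the level that is upper triangular modulo $N_1$ and trivial modulo $r^h$.
Put
\[
X_F=X_{K_F},\qquad M_F=eH^d_c(X_F,\cO)_\fm.
\]
For this level we take $V$ to be the group of units congruent to $1$ modulo $r^h$.

Put $\Gamma_n=\Gamma/\Gamma^{p^{n-1}}$, and let $\langle\,\cdot\,\rangle\colon Y_n\to\Gamma_n$ be the reciprocity map.
Write $\xi_F=\xi\circ N_{F/\Q}$.
For $z\in H^d_c(X_F,k)$ we define
\[
\theta_n(z)=\int_{Y_n}\xi_F(y)\langle y\rangle\cdot j_n^*z\ \in k[\Gamma_n].
\]
We use the same symbol for the composite with reduction on $H^d_c(X_F,\cO)$.
The statement to be propagated up the tower is:
\begin{equation}\tag{$*_F$}
\text{there are $z\in\Fitt_{R_F}(I_F)\,M_F$ and $n\geq s$ with $\theta_n(z)\neq0$.}
\end{equation}

\begin{rem}\label{rem:star}
Such a class $z$ is killed by $I_F$, so it is $\pi_F$-isotypic by strong multiplicity one.
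Projecting it to sign $\varepsilon$ changes no $\theta_n(z)$.
As $z$ is ordinary, we may therefore assume $z=\delta(W)$ with $W$ admissible.
Then $\bL(W,\xi_F)$ lies in $\Lambda$, and its reduction is $\varprojlim_n\alpha^{-dn}\theta_n(z)\neq0$.
Since $k[[\Gamma]]$ is a domain, we also have $\theta_n(z)^p\neq0$ for large $n$.
\end{rem}

\begin{prop}\label{prop:base}
For $F=\Q$, the classes $\delta(W_V)$ are integral, and $\bL_S(\xi)\not\equiv0\pmod\varpi$.
Moreover, $(*_\Q)$ holds for suitable $h$ and $N_1$.
\end{prop}

\begin{proof}
By \eqref{eq:defL} and \cite{MTT86}, the map $\delta$ sends $f_\alpha$ to a unit multiple of its normalized modular symbol.
The Kirillov function of $f_\alpha$ takes the value $1$ at $1$.
So the first two claims follow from Lemmas \ref{lem:kir} and \ref{lem:xi}.

Let $z_0\in M_0$ be the class of $f_S$.
It is obtained from that of $f_\alpha$ by degeneracy maps with coefficients in $\cO$, and it is killed by the augmentation ideal $I_0$ of $R_0$.
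By (iii) and Tate's theorem on complete intersections (see \cite{dSRS97}), we have $\Ann(I_0)=\Fitt_{R_0}(I_0)$.

Take the presentation in Proposition \ref{prop:def}(3) and add the relation $\beta(1+p)-1$.
Lemma \ref{lem:fitt} gives an element $t_0\in R_\Q^{\no}$ that generates $\Fitt_{R_0}(I_0)$.
Since $M_0$ is free, $z_0=t_0m_0$ for some $m_0\in M_0$.

Apply to $z_0$ and $m_0$ a combination of unipotent matrices at $r$ that cuts the Kirillov function of $f_S$ down to $1+r\Z_r$, as in Lemma \ref{lem:kir}(1).
Choose $h$ and $N_1$ so that the resulting classes $z$ and $m_1$ lie in $M_\Q$.
Then $z=t_0m_1$.
By Proposition \ref{prop:birch}, the classes $\alpha^{-n}\theta_n(z)$ converge to the reduction of $r^{h-1}\bL_S(\xi)$, which is nonzero.

It remains to pass from $R_0$ to $R_\Q$.
Put $D=(1+p\Z_p)/U_\Q$.
This cyclic group acts freely on $X_\Q$ and fixes $m_1$.
On modular curves the $\fm$-part of the cohomology lies in degree one.
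By the Hochschild--Serre spectral sequence, $H^i(D,M_\Q)=0$ for $i>0$.
Hence $m_1$ is a norm.
By (ii) this means that $m_1=\mathcal{N}m$ with $m\in M_\Q$, where $\mathcal{N}=\sum_{0\le i<\#D}\beta(1+p)^i$.

A presentation of $R_\Q$ is obtained from that of $R_0$ by multiplying the last relation by $\mathcal{N}$.
So $\mathcal{N}t_0\in\Fitt_{R_\Q}(I_\Q)$, and $z=\mathcal{N}t_0m$ proves $(*_\Q)$.
\end{proof}

\subsection{Smith theory}\label{ss:smith}

Let $F'/F$ be a cyclic step.
We write $X=X_F$ and $X'=X_{F'}$, and mark the other objects over $F'$ with a prime.
The group $\Delta$ acts on $X'$ and on $Y'_n$, compatibly with $j'_n$.
We have $K_{F'}^\Delta=K_F$ and $(V'_n)^\Delta=V_n$.

\begin{lem}\label{lem:fixed}
The natural maps identify $X$ and $Y_n$ with open and closed subsets of $(X')^\Delta$ and $(Y'_n)^\Delta$.
A point of $(Y'_n)^\Delta$ is mapped into $X$ by $j'_n$ only if it lies in $Y_n$.
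\end{lem}

\begin{proof}
The space $X'$ is the quotient of $\bG(\A_{F',f})\times(\C\setminus\R)^{pd}$ by a free action of $H=\bG(F')\times K_{F'}$.
Comparing a lift of a fixed point with its conjugates, we obtain a locally constant invariant in $H^1(\Delta,H)$.
This invariant is trivial exactly when the point has a fixed lift.
By freeness, two fixed lifts differ by an element of $H^\Delta$.
So $X$ is the locus where the invariant is trivial.

The same applies to $Y'_n$, with the group $(F')^\times\times V'_n$.
By Hilbert's Theorem 90, it remains to show that $u\mapsto g_n^{-1}a(u)g_n$ induces a map
\[
H^1(\Delta,V'_n)\to H^1(\Delta,K_{F'})
\]
with trivial kernel.
We check this above each rational prime $q$.

If $q\notin S$, the source is trivial because $F'/F$ is unramified.
If $q=r$, it is trivial because the group is pro-$r$.

If $q\mid N_1$, we map $K_{F'}$ to the product of the multiplicative groups of the residue fields above $q$, by the ratio of the diagonal entries.
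The composite is the reduction map on units.
It has pro-$q$ kernel, so it is injective on $H^1$.

Finally let $q=p$.
We have
\[
g_n^{-1}a(u)g_n=\begin{pmatrix}u&(u-1)/p^n\\0&1\end{pmatrix}.
\]
Reduction modulo $p$ maps $K_{F'}$ to $\mu_{F'}\ltimes\cO_{F',p}/p$.
If we identify $1+p^n\cO_{F',p}$ with $\cO_{F',p}$ by $p^{-n}\log$, the composite is the reduction map onto $\cO_{F',p}/p$.
This is injective on $H^1$, since $p$ kills $H^1(\Delta,\cO_{F',p})$.
The inclusion into the semidirect product has trivial kernel on $H^1$, since the quotient $\mu_{F'}$ lifts equivariantly.
\end{proof}

Let $\cP$ be the set of primes $w\nmid S$ of $F'$ that are split over $F$.
It has density one.
The group $\Delta$ acts on the polynomial ring $k[T_w\mid w\in\cP]$.
For $Q$ in this ring, let $\ol{Q}$ be the polynomial obtained by replacing each $T_w$ by $T_v$, where $v$ lies below $w$.

\begin{prop}\label{prop:smith}
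Let $m\in H^d_c(X,k)_\fm$.
There are a $\Delta$-invariant class $m'\in H^{pd}_c(X',k)_{\fm'}$ and a constant $c\in\F_p^\times$ such that
\[
\theta'_n\big((\Nm Q)\,m'\big)=c\cdot\theta_n(\ol{Q}\,m)^p
\]
for all $Q\in k[T_w\mid w\in\cP]$ and all $n\geq s$.
\end{prop}

\begin{proof}
For a manifold $Z$ with an action of $\Delta$, let $\hH^*_\Delta(Z)$ be the Tate hypercohomology of $\mathrm{R}\Gamma_c(Z,k)$.
It vanishes if the action is free.
Hence restriction gives the localization isomorphism
\begin{equation}\label{eq:loc}
\hH^*_\Delta(Z)\simeq\hH^*_\Delta(Z^\Delta)=H^*_c(Z^\Delta,k)\otimes\hH^*(\Delta,k).
\end{equation}
Let $\mathbf{u}$ be a generator of $\hH^2(\Delta,\F_p)$, and put $b=(p-1)d/2$.
A superscript $(p)$ denotes the effect of the Frobenius automorphism of $k$ on coefficients.

\emph{Step 1: Hecke operators.}
Let $v$ lie below a prime in $\cP$.
The operator $\bT_v=\prod_{w\mid v}T_w$ is given by an equivariant correspondence of finite coverings.
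So it acts on $\hH^*_\Delta(X')$.
Over the fixed locus, the non-fixed sheets carry a free action and contribute nothing.
Thus, under \eqref{eq:loc}, it acts through the fixed locus of the correspondence.

The components at $v$ of the levels involved are induced $\Delta$-groups, so their $H^1$ is trivial.
Therefore both projections preserve the invariant in the proof of Lemma \ref{lem:fixed}.
It follows that $\bT_v$ preserves the summand belonging to $X$ and acts on it as $T_v$ (cf.\ \cite{TV16}).

\emph{Step 2: construction of $m'$.}
Let $\ol{a}_v\in k$ be the eigenvalue of $T_v$ at $\fm$, and let $\fn$ be the ideal generated by the operators $\bT_v-\ol{a}_v^{\,p}$.
Let $\zeta\in\hH^{pd}_\Delta(X')$ be the class that restricts to $m^{(p)}\mathbf{u}^b$ on $X$ and to zero on the rest of $(X')^\Delta$.
By Step 1, it lies in the $\fn$-part.

Consider the spectral sequence $\hH^i(\Delta,H^j_c(X',k))\Rightarrow\hH^{i+j}_\Delta(X')$.
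Over $\ol{k}$, decompose $H^j_c(X',k)$ into generalized eigenspaces for the $T_w$ with $w\in\cP$.
Systems of eigenvalues that are not fixed by $\Delta$ give induced modules, which do not contribute.
If a fixed system has eigenvalues $b_v$, then $\bT_v$ has eigenvalue $b_v^p$ on it.
So it occurs in the $\fn$-part only if $b_v=\ol{a}_v$ for all $v$.
By (i) and the Chebotarev density theorem, this eigenspace is the $\fm'$-part, and it vanishes for $j\neq pd$.
We obtain
\begin{equation}\label{eq:degen}
\hH^{pd}_\Delta(X')_\fn\simeq\hH^0\big(\Delta,H^{pd}_c(X',k)_{\fm'}\big).
\end{equation}
Let $m'$ be an invariant class that represents $\zeta$.

The map $\Nm$ is a ring homomorphism modulo traces.
So $\Nm Q$ is congruent modulo traces to $\ol{Q}^{(p)}$ evaluated at the operators $\bT_v$.
By Step 1, the class $(\Nm Q)m'$ corresponds under \eqref{eq:degen} to the class $\zeta_Q$ that restricts to $(\ol{Q}m)^{(p)}\mathbf{u}^b$ on $X$ and to zero on the rest of the fixed locus.

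\emph{Step 3: periods.}
The group $\Delta$ preserves the orientation of $Y'_n$ and the function $\xi_{F'}(y)\langle y\rangle$.
So $\theta'_n$ is induced by a morphism
\[
\mathrm{R}\Gamma_c(X',k)\to\mathrm{R}\Gamma_c(Y'_n,k)\to k[\Gamma_n][-pd]
\]
in the derived category of $k[\Delta]$-modules, with trivial action on the target.
By the functoriality of the spectral sequence, $\theta'_n((\Nm Q)m')$ is the image of $\zeta_Q$ in $\hH^0(\Delta,k[\Gamma_n])=k[\Gamma_n]$.

Let $i\colon Y_n\to Y'_n$ be the inclusion.
Translations trivialize its normal bundle equivariantly, with fiber $(\R[\Delta]/\R)^d$.
This representation has no invariants and does not depend on $n$.
So the equivariant Euler class is $c^{-1}\mathbf{u}^b$ for a fixed $c\in\F_p^\times$.
We claim that
\[
(j'_n)^*\zeta_Q=c\cdot i_*\,j_n^*(\ol{Q}m)^{(p)},
\]
where $i_*$ is the Gysin map.
Indeed, $i^*i_*$ is multiplication by the Euler class, so the two sides agree on $Y_n$.
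By Lemma \ref{lem:fixed}, both vanish on the rest of $(Y'_n)^\Delta$.
The claim follows from \eqref{eq:loc}.

The Gysin map is compatible with integration.
The restriction of $\xi_{F'}(y)\langle y\rangle$ to $Y_n$ is $(\xi_F(y)\langle y\rangle)^p$, because $N_{F'/F}\,y=y^p$ there.
Hence
\[
\theta'_n((\Nm Q)m')=c\int_{Y_n}\big(\xi_F(y)\langle y\rangle\big)^p\cdot j_n^*(\ol{Q}m)^{(p)}=c\cdot\theta_n(\ol{Q}m)^p.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:period}}\label{ss:proof}

\begin{prop}\label{prop:ascent}
In a cyclic step, $(*_F)$ implies $(*_{F'})$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:def}, Theorem \ref{thm:alg} applies to $R'=R_{F'}$ and $R=R_F$.
Let $t$, $t'$ and $\wt{t}$ be as in that theorem.
By $(*_F)$ and Remark \ref{rem:star}, there are $m\in M_F/\varpi$ and $n$ with $\theta_n(tm)^p\neq0$.
Let $m'$ be the class given by Proposition \ref{prop:smith}.

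The traces of Frobenius at the primes in $\cP$ generate $R_{F'}$ topologically.
Approximate $\wt{t}$ by a polynomial in them, modulo a $\Delta$-stable open ideal that kills $M_{F'}/\varpi$ and $M_F/\varpi$.
We obtain $Q$ such that $\ol{Q}$ acts as $t$ on $M_F/\varpi$ and $\Nm Q$ acts as $\Nm\wt{t}$ on $M_{F'}/\varpi$.

Choose $l\geq1$ such that $U_p^l=e$ on the finite modules $H^d_c(X,k)$ and $H^{pd}_c(X',k)$.
Apply Proposition \ref{prop:smith} with $n+l$ in place of $n$, and project to $k[\Gamma_n]$.
By \eqref{eq:dist}, we get
\[
\theta'_n\big((\Nm\wt{t}\,)\,em'\big)=c\cdot\theta_n(tm)^p\neq0.
\]

The action of $\Delta$ on $M_{F'}$ is semilinear over $R_{F'}$, as one checks on the operators $T_w$.
The class $em'$ is invariant.
So Theorem \ref{thm:alg} shows that $(t'-\Nm\wt{t}\,)em'$ is a trace in $M_{F'}/\varpi$.
The map $\theta'_n$ is $\Delta$-invariant and takes values in characteristic $p$, so it kills traces.
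Thus $\theta'_n(t'em')\neq0$.
By (i), the class $em'$ lifts to $M_{F'}$.
This proves $(*_{F'})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period}]
By Propositions \ref{prop:base} and \ref{prop:ascent}, condition $(*_F)$ holds for every $F$.
We show by induction along cyclic steps that the classes $\delta(W_V)$ over $F$ are integral and that $\bL_S(\Ind\xi_F)\not\equiv0\pmod\varpi$.
For $F=\Q$ this is Proposition \ref{prop:base}.

Assume it for $F$, and let $F'/F$ be a cyclic step.
The expression \eqref{eq:defL} is multiplicative in direct sums.
Comparing values at all $\kappa$, we find
\[
\bL_S(\Ind\xi_{F'})=\prod_{\phi}\bL_S(\Ind(\xi_F\phi)),
\]
where $\phi$ runs over the characters of $\Delta$.
By \eqref{eq:int}, each factor lies in $\Lambda$ and is congruent to $\bL_S(\Ind\xi_F)$.
So $\bL_S(\Ind\xi_{F'})$ lies in $\Lambda$ and is nonzero modulo $\varpi$.

By $(*_{F'})$ and Remark \ref{rem:star}, there is an admissible vector $W$ over $F'$ such that $\delta(W)$ is integral and $\bL(W,\xi_{F'})\not\equiv0\pmod\varpi$.
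In the identity of Lemma \ref{lem:kir}(2), the coefficients of $B$ therefore cannot all have positive valuation.
Hence some value $W_\Sigma(y)$ has valuation at most $0$.
By Lemma \ref{lem:kir}(1), all the classes $\delta(W_V)$ over $F'$ are integral.
This completes the induction.

Finally, suppose that $c\,\delta(W_V)$ is integral for one $V$.
By Lemma \ref{lem:kir}(1), the same holds for all $V$, so $c\,\bL_S(\Ind\xi_F)$ has integral coefficients.
Since $\bL_S(\Ind\xi_F)\not\equiv0\pmod\varpi$, we get $c\in\ol\Z_p$.
\end{proof}

\section{Arithmetic applications}\label{sec:arith}

\subsection{Congruences for Artin twists}\label{ss:cong}

\begin{thm}\label{thm:cong}
Let $\tau$, $\eta$ and $S$ be as in Theorem \ref{thm:C}.
The values $\cL_S(\tau\otimes\eta\kappa)$ are interpolated by an element $\bL_S(\tau\otimes\eta)$ of $\Lambda$, and
\[
\bL_S(\tau\otimes\eta)\equiv\bL_S(\eta)^{\dim\tau}\pmod\varpi.
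\]
\end{thm}

\begin{proof}
By multiplicativity, we may assume that $\tau$ is irreducible.
Let $\wt{F}$ be the field that it cuts out, and put $\varepsilon=\eta(-1)$.
Since $p$-groups are monomial, $\tau=\Ind\phi$ for a character $\phi$ of $p$-power order of some $F\subset\wt{F}$.
Then $\tau\otimes\eta=\Ind(\phi\eta_F)$, where $\eta_F=\eta\circ N_{F/\Q}$.

Suppose first that $r\in S$.
By Theorem \ref{thm:period} and \eqref{eq:int}, the element $\bL_S(\Ind(\phi\eta_F))$ lies in $\Lambda$ and is congruent to $\bL_S(\Ind\eta_F)$.
For a cyclic step $F_2/F_1$, the factorization over the characters of $\Gal(F_2/F_1)$ gives in the same way
\[
\bL_S(\Ind\eta_{F_2})\equiv\bL_S(\Ind\eta_{F_1})^p\pmod\varpi.
\]
The congruence follows by induction.

If $r\notin S$, put $S_1=S\cup\{r\}$.
Using the spherical vector at $r$ in Proposition \ref{prop:birch}, we see that $\bL_S(\tau\otimes\eta)$ exists in $\Lambda[1/p]$.
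Its product with the Euler factor at $r$ is $\bL_{S_1}(\tau\otimes\eta)$.
This Euler factor is nonzero modulo $\varpi$, and it is congruent to the $(\dim\tau)$-th power of the Euler factor for $\eta$.
Since $k[[\Gamma]]$ is a domain, both claims pass from $S_1$ to $S$.
\end{proof}

\subsection{Kida's formula}\label{ss:kida}

Let $F/\Q$ be a finite Galois $p$-extension.
Put $F_\infty=F\Q_\infty$ and $\Gamma_F=\Gal(F_\infty/F)\subset\Gamma$.
Using suitable translates of the new vectors in $\Sigma$, we obtain the primitive $p$-adic $L$-function $\bL(f/F)\in\cO[[\Gamma_F]][1/p]$.
Its value at a finite order character $\kappa$ of $\Gamma_F$ is $\cL_{\{p\}}(\Ind\kappa)$.
Let $\mu(f/F)$ and $\lambda(f/F)$ be its invariants, computed in $\cO[[\Gamma_F]]$.

For a prime $w\nmid p$ of $F_\infty$, let $v$ be the prime of $F$ below it, and let $P_v(X)$ be the Euler polynomial of $f$ at $v$.
Let $d_w(F)$ be the multiplicity of $Nv^{-1}$ as a root of $P_v(X)$ modulo $\varpi$.
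Define $d_w(\Q)$ in the same way from the rational prime below $w$.
Let $e_w$ be the ramification index of $w$ in $F_\infty/\Q_\infty$.

\begin{thm}\label{thm:kida}
We have $\bL(f/F)\in\cO[[\Gamma_F]]$.
The conditions $\mu(f/F)=0$ and $\mu(f/\Q)=0$ are equivalent.
When they hold,
\[
\lambda(f/F)=[F_\infty:\Q_\infty]\,\lambda(f/\Q)+\sum_{w\nmid p}\big(e_w\,d_w(\Q)-d_w(F)\big),
\]
where $w$ runs over the finite primes of $F_\infty$ not above $p$.
\end{thm}

\begin{proof}
For any sufficiently large $S$, we have $\bL_S(\Ind1_F)=\bL(f/F)\prod_{v\in\Sigma}E_v(1)$.
The Euler factors are nonzero modulo $\varpi$.
So the first two claims follow from Theorem \ref{thm:cong} with $\tau=\Ind1_F$.

Assume that the $\mu$-invariants vanish.
The inclusion $\cO[[\Gamma_F]]\subset\Lambda$ multiplies $\lambda$-invariants by $[\Gamma:\Gamma_F]$, and $[F:\Q]=[\Gamma:\Gamma_F][F_\infty:\Q_\infty]$.
The index of the decomposition group of $v$ in $\Gamma_F$ is the number of primes $w$ above $v$.
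Hence the $\lambda$-invariant of $E_v(1)$ in $\cO[[\Gamma_F]]$ is $\sum_{w\mid v}d_w(F)$.
The congruence of Theorem \ref{thm:cong} now gives
\[
\lambda(f/F)+\sum_wd_w(F)=[F_\infty:\Q_\infty]\Big(\lambda(f/\Q)+\sum_{w_0}d_{w_0}(\Q)\Big).
\]
Here $w$ and $w_0$ run over the primes of $F_\infty$ and $\Q_\infty$ above $S\setminus\{p\}$.
The residue field of $w_0$ has no $p$-extension, so $\sum_{w\mid w_0}e_w=[F_\infty:\Q_\infty]$.
This proves the formula with the sum restricted to $S$.
The remaining terms vanish.
\end{proof}

\subsection{Non-vanishing of $L$-values}\label{ss:nonvan}

\begin{cor}\label{cor:nonvan}
Let $\tau$, $\eta$ and $S$ be as in Theorem \ref{thm:C}.
Suppose that $\bL_S(\eta)$ has $\mu=0$, and let $\lambda_S$ be its $\lambda$-invariant.
Then $L(f,\tau\otimes\eta\kappa,1)=0$ for at most $\lambda_S\dim\tau$ finite order characters $\kappa$ of $\Gamma$.
In particular, if $\cL_S(\eta)$ is a $p$-adic unit, then none of these values vanishes.
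\end{cor}

\begin{proof}
By Theorem \ref{thm:cong}, the series $\bL_S(\tau\otimes\eta)$ has $\mu=0$ and $\lambda=\lambda_S\dim\tau$.
Apply the Weierstrass preparation theorem.
\end{proof}

For $p=3$, He--Yan \cite[Corollary 1.13]{HY26} prove $\mu(f/\Q)=0$ whenever $f$ is ordinary and $\ol\rho$ is absolutely irreducible.
So for $p=3$, Kida's formula and the case $\eta=1$ of Corollary \ref{cor:nonvan} hold under Assumption \ref{ass:f} alone.

\subsection{Elliptic curves}\label{ss:ell}

Let $E/\Q$ be an elliptic curve whose newform $f$ satisfies Assumption \ref{ass:f}.
Then $\Omega^\pm$ agrees with the N\'eron period up to a $p$-adic unit \cite[\S3]{GV00}.
Let $X(E/F_\infty)$ be the Pontryagin dual of $\Sel_{p^\infty}(E/F_\infty)$.

\begin{thm}\label{thm:ell}
Suppose that $\mu(f/\Q)=0$ and that $\bL(f/\Q)$ generates the characteristic ideal of $X(E/\Q_\infty)$.
Then, for every finite Galois $p$-extension $F/\Q$:
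\begin{itemize}
\item[(1)] $L(E/F,\kappa,1)\neq0$ for all but finitely many finite order characters $\kappa$ of $\Gamma_F$;
\item[(2)] $\bL(f/F)$ and $X(E/F_\infty)$ both have $\mu=0$, and their $\lambda$-invariants are equal.
\end{itemize}
If $E$ has no complex multiplication, all the hypotheses hold for all but finitely many primes $p$ of good ordinary reduction.
\end{thm}

\begin{proof}
Theorem \ref{thm:kida} gives $\mu(f/F)=0$, and hence (1).
By the algebraic Kida formula (\cite{HM99}; see also \cite[\S4.4]{Kat24}), the module $X(E/F_\infty)$ is torsion with $\mu=0$.
Its $\lambda$-invariant satisfies the formula of Theorem \ref{thm:kida}, with $d_w(F)$ replaced by the corank of $E(F_{\infty,w})[p^\infty]$, and likewise for $\Q$.

This corank is the number of Frobenius eigenvalues congruent to $1$ on the inertia invariants of $V_pE$.
By the Weil pairing, it is also the number of eigenvalues congruent to $Nv$ on the inertia coinvariants.
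That number is $d_w(F)$.
So the two formulas coincide, which proves (2).

For the last assertion, $\ol\rho$ is surjective onto $\GL_2(\F_p)$ for large $p$ by Serre's theorem.
For such ordinary $p$, the main conjecture over $\Q$ holds integrally \cite{BCS25}.
The $\mu$-invariant over $\Q$ vanishes for all but finitely many ordinary $p$ by \cite{Gre26}.
\end{proof}

\begin{rem}
In the situation of Theorem \ref{thm:ell}, either divisibility in the main conjecture over $F$, even after inverting $p$, implies the full integral main conjecture with N\'eron periods.
Divisibilities of this kind were proved by Wan \cite{Wan15} under additional hypotheses.
\end{rem}

\end{document}
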